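\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[The critical H\"older exponent for uniqueness in law]{Jump-Diffusions in Hilbert Spaces: The Critical H\"older Exponent for Uniqueness in Law}
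\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far the Lipschitz condition for stochastic partial differential equations (SPDEs) with path dependent coefficients can be relaxed when the Wiener noise is non-degenerate. To every strongly continuous semigroup and every admissible covariance we attach an exponent $\beta_*$, read off from the spectrum of the linear equation. Equations driven by a Wiener process and a compensated Poisson random measure are well posed in law if their coefficients are H\"older continuous with exponent $\beta>\beta_*$. For every $\beta<\beta_*$ uniqueness in law fails for some scalar volatility with values in $[1,2]$. If the spectrum decays like a power, uniqueness persists at $\beta=\beta_*$. The exponent is $1/2$ in finite dimensions and $3/4$ for the heat equation with space-time white noise. We also show that the Stroock--Varadhan uniqueness theorem fails in Hilbert spaces, even for autonomous, state dependent, uniformly elliptic H\"older coefficients. For SDEs whose Wiener process has eigenvalues of order $j^{-q}$, $1<q<2$, we find the exact threshold $1/q$ in this class as well.
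\end{abstract}

\maketitle

\section{Introduction}

Let $A$ generate a strongly continuous semigroup $S$ on a Hilbert space $H$. Filipovi\'c, Tappe and Teichmann \cite{FTT} developed a theory of existence, uniqueness and stability for perturbations of $dr_t=Ar_t\,dt$ by a drift, a Wiener process and a Poisson random measure, with coefficients that may depend on the whole past of the solution. Their theory rests on a Lipschitz condition. For state dependent diffusions in finite dimensions this condition is not needed if the noise is non-degenerate: by the theorem of Stroock and Varadhan \cite{SV}, a continuous elliptic volatility determines the law. We ask what remains of this principle in the presence of memory and of infinitely many dimensions.

We consider equations of the form
\begin{equation}\label{spde}
\begin{aligned}
dr_t={}&\big(Ar_t+B\alpha(t,r)\big)dt+B\sigma(t,r)\,dW_t\\
&+\int_EB\gamma(t,r,y)\big(\mu(dt,dy)-F(dy)dt\big).
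\end{aligned}
\end{equation}
Here $W$ is a cylindrical Wiener process and the fixed operator $B$ describes the colour of the noise. Trace class noise corresponds to $B=Q^{1/2}$ and white noise to $B={\rm Id}$. Non-degeneracy means that $\sigma$ and $\sigma^{-1}$ are bounded. Let $s_1^2\ge s_2^2\ge\dots$ be the eigenvalues of the covariance of the Gaussian process $\int_0^tS_{t-s}B\,dW_s$ in $L^2(0,T;H)$, and set
\[
\Lambda(\eps)=\sum_i\log\Big(1+\frac{s_i^2}{\eps^2}\Big),\qquad
\beta_*=\liminf_{\eps\to0}\frac{\log\Lambda(\eps)}{2\log(1/\eps)} .
\]
Our main result is that $\beta_*$ is the critical H\"older exponent for \eqref{spde}, whatever the semigroup. Above $\beta_*$ every equation has a solution which is unique in law (Theorem \ref{thm-unique}). Below $\beta_*$ there is an equation having two strong solutions with mutually singular laws (Theorem \ref{thm-nonunique}). If $s_i\asymp i^{-1/p}$ with $p<2$, then uniqueness in law holds for all $\beta$-H\"older coefficients if and only if $\beta\ge p/2$.

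Memory is not the only source of non-uniqueness. In Theorem \ref{thm-markov} we construct autonomous, state dependent counterexamples. For the heat equation with space-time white noise they exist for every $\beta<1/2$. For $A=0$ and eigenvalues of $Q$ of order $j^{-q}$, $1<q<2$, they exist for every $\beta<1/q=\beta_*$, which is optimal. Letting $q$ tend to $1$, we see that no H\"older condition can replace the Lipschitz condition of \cite{FTT} in general, even for non-degenerate noise.

The mechanism can be seen informally in the case $H=\mathbb R$, $A=0$. From $n$ increments of a path one can detect a relative change of the volatility of order $n^{-1/2}$. The oscillations of the path at this scale have size $n^{-1/2}$, so such a change moves the path by about $n^{-1}$. A $\beta$-H\"older functional can respond to this displacement by changing the volatility by $n^{-\beta}$. If $\beta<1/2$, the response exceeds its cause, and an infinitesimal signal at time zero can be amplified. If $\beta\ge1/2$, the response can instead be cancelled by a change of measure. In general, $\Lambda(\eps)$ measures both how well the volatility can be detected at resolution $\eps$ and how much the cancellation costs. Accordingly, our proof of uniqueness has three steps:
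\begin{itemize}
\item identify $\Lambda(\eps)$ with the cost of a deterministic linear control problem;
\item use a nearly optimal control to keep an arbitrary solution close to an explicit approximation scheme, at bounded relative entropy;
\item apply this to the extreme points of the set of solutions.
\end{itemize}

Uniqueness in law for non-Lipschitz volatilities in infinite dimensions was proved analytically by Zambotti \cite{Z}, by Athreya, Bass, Gordina and Perkins \cite{ABGP} and by Bass and Perkins \cite{BP}. They assume summability or structural conditions in addition to H\"older continuity, and Theorem \ref{thm-markov} shows that some such condition is necessary. The idea of coupling a solution to an approximation through a controlled drift is due, in this context, to Kulik and Scheutzow \cite{KS}. They obtained uniqueness in law for finite dimensional delay equations with $\beta>1/2$. Han applied it to the heat equation for $\beta>3/4$ \cite{Han1} and to the wave equation \cite{Han2}. We replace their linear feedback by an optimal control, which allows for arbitrary semigroups and covariances, and we reach the endpoint by an extremality argument in the tradition of Jacod and Yor \cite{JY}. The exponent $3/4$ is also known from the work of Mytnik and Perkins \cite{MP} on pathwise uniqueness and from the counterexample of Mueller, Mytnik and Perkins \cite{MMP}, whose volatility degenerates at zero. We are not aware of earlier counterexamples to uniqueness in law for uniformly elliptic H\"older coefficients. Our cascade of time intervals accumulating at zero is borrowed from Tsirelson \cite{T}.

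The article is organized as follows. Section \ref{sec-setting} fixes the setting, and Section \ref{sec-control} treats the control problem. Existence is proved in Section \ref{sec-existence}, uniqueness and stability in Section \ref{sec-unique}, and non-uniqueness in Section \ref{sec-nonunique}. Section \ref{sec-markov} deals with state dependent coefficients. Appendix \ref{app} contains the result on extreme points that we need.

\section{Setting and definitions}\label{sec-setting}

\subsection{The equation}
Fix $T>0$ and separable real Hilbert spaces $H$ and $U\neq\{0\}$, and let $(e_j)$ be an orthonormal basis of $U$. We write $\|\cdot\|$ for vector and operator norms and $\|\cdot\|_2$ for Hilbert--Schmidt norms. For an operator valued function $k$ we set $\tn{k}^2:=\int_0^T\|k(t)\|_2^2dt$. Let $(S_t)$ be a $C_0$-semigroup on $H$ with generator $A$, and let $M:=\sup_{t\le T}\|S_t\|$. The following assumption is in force throughout.

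\begin{assumption}\label{ass-K}
The operator $B\in L(U,H)$ is injective, and $K(t):=S_tB$ satisfies $\tn{K}<\infty$.
\end{assumption}

The noise consists of a cylindrical Wiener process $W$ on $U$, with coordinates $W^j$, and a Poisson random measure $\mu$ on $[0,T]\times E$ with compensator $\nu:=dt\otimes F$. Here $E$ is a standard Borel space and $F$ is $\sigma$-finite. Both $W$ and $\mu$ refer to the same filtration. Hence they are independent, and their joint increments are independent of the past, see \cite[Sec.~2.5]{FTT}.

Stochastic convolutions with general semigroups need not have continuous versions \cite{VW}. We therefore take $\X:=L^2(0,T;H)$ as path space, and no contractivity of $S$ will be needed. For $x\in\X$ let $x^t:=x\one_{[0,t]}$. The coefficients are maps
\[
\alpha:[0,T]\times\X\to U,\quad \sigma:[0,T]\times\X\to L(U),\quad\gamma:[0,T]\times\X\times E\to U .
\]

\begin{assumption}\label{ass-ell}
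The maps $\alpha$, $\gamma$ and $\sigma u$, $u\in U$, are Borel measurable, and their values at $(t,x)$ depend on $x$ only through $x^t$. The operators $\sigma(t,x)$ are invertible, and there is a constant $L$ with
\[
\|\alpha(t,x)\|,\ \|\sigma(t,x)\|,\ \|\sigma(t,x)^{-1}\|,\ \|\gamma(t,x,\cdot)\|_{L^2(F;U)}\le L .
\]
\end{assumption}

\begin{assumption}\label{ass-hol}
For some $\beta\in(0,1)$ and all $x,x'\in\X$ we have
\[
\int_0^T\Big(\|\sigma(t,x)-\sigma(t,x')\|^2+\|\gamma(t,x,\cdot)-\gamma(t,x',\cdot)\|_{L^2(F;U)}^2\Big)dt\le L^2\|x-x'\|_\X^{2\beta}.
\]
\end{assumption}

\begin{remark}
By Jensen's inequality, Assumption \ref{ass-hol} holds, with a suitable constant, for uniformly $\beta$-H\"older functions of the present state $x_t$. It also holds for such functions of finitely many states $x_{\delta_1t},\dots,x_{\delta_mt}$ with $0<\delta_i\le1$, as in \cite[Sec.~10]{FTT}, and of the past $x^t\in\X$. Here $x_t$ is read as $\lim_nn\int_{t-1/n}^tx_sds$ if this limit exists, and as $0$ otherwise. The drift need not be continuous.
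\end{remark}

Fix $h\in\X$. The initial condition $r_0=h_0\in H$ corresponds to $h_t=S_th_0$.

\begin{definition}
A {\rm solution} of \eqref{spde} consists of a filtered probability space carrying $W$ and $\mu$, and of an $\X$-valued random variable $r$ such that $(r^t)$ is adapted and, $\PP\otimes dt$-almost everywhere,
\begin{align*}
r_t=h_t&+\int_0^tK(t-s)\alpha(s,r)ds+\int_0^tK(t-s)\sigma(s,r)dW_s\\
&+\int_0^t\!\!\int_EK(t-s)\gamma(s,r,y)(\mu-\nu)(ds,dy).
\end{align*}
It is {\rm strong} if it is adapted to the completed filtration of $(W,\mu)$.
\end{definition}

To shorten formulas, we regard $\mathbb W:=(W,\mu-\nu)$ as a cylindrical martingale on $\mathbb U:=U\oplus L^2(F)$ and define $\Sigma(t,x)\in L(\mathbb U,U)$ by
\[
\Sigma(t,x)(u,\phi):=\sigma(t,x)u+\int_E\gamma(t,x,y)\phi(y)F(dy).
\]
Then $\|\Sigma\|\le2L$ and
\begin{equation}\label{hol}
\int_0^T\|\Sigma(t,x)-\Sigma(t,x')\|^2dt\le L^2\|x-x'\|_\X^{2\beta}.
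\end{equation}
For a kernel $k$ of Hilbert--Schmidt operators on $U$ and a bounded predictable $L(\mathbb U,U)$-valued process $\Phi$ we write $(k\star\Phi)_t:=\int_0^tk(t-s)\Phi_s\,d\mathbb W_s$. The It\^o isometries give
\begin{equation}\label{iso}
\E\int_0^T\|(k\star\Phi)_t\|^2dt\le\tn{k}^2\,\E\int_0^T\|\Phi_t\|^2dt .
\end{equation}

A bounded drift is irrelevant for existence and uniqueness in law. Indeed, replacing $W$ by $W+\int\sigma^{-1}\alpha\,ds$ and applying Girsanov's theorem gives a bijection between the laws of $(W,\mu,r)$ for the equations with and without drift. In all proofs we therefore take $\alpha=0$, and the equation becomes
\[
r=\cI(r),\qquad\text{where }\cI(r):=h+K\star\Sigma(\cdot,r).
\]

\subsection{The critical exponent}
For $\tau\in(0,T]$ consider the Hilbert--Schmidt operator
\[
\cL_\tau:L^2(0,\tau;U)\to L^2(0,\tau;H),\qquad(\cL_\tau v)_t:=\int_0^tK(t-s)v_sds .
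\]
The operator $\cL_\tau\cL_\tau^*$ is the covariance of $\int_0^\cdot K(\cdot-s)dW_s$ in $L^2(0,\tau;H)$. Let $s_i(\tau)$ be the singular values of $\cL_\tau$, and set
\[
\Lambda_\tau(\eps):=\sum_i\log\big(1+\eps^{-2}s_i(\tau)^2\big)=\log\det\big({\rm Id}+\eps^{-2}\cL_\tau\cL_\tau^*\big).
\]
We omit $\tau$ if $\tau=T$.

\begin{definition}
The {\rm critical exponent} of $(A,B)$ is
\[
\beta_*:=\liminf_{\eps\to0}\frac{\log\Lambda(\eps)}{2\log(1/\eps)} .
\]
\end{definition}

Since $\Lambda(\eps)\le\eps^{-2}\sum_is_i^2$, we have $\beta_*\le1$. Let $n(s):=\#\{i:s_i>s\}$. Then $\Lambda(\eps)=\int_0^\infty 2s\,n(s)(\eps^2+s^2)^{-1}ds$. Consequently, for $0<p<2$,
\begin{equation}\label{power}
n(\eps)\asymp\eps^{-p}\quad\text{implies}\quad\Lambda(\eps)\asymp\eps^{-p}\text{ and }\beta_*=p/2 ,
\end{equation}
where $\asymp$ means that the quotient stays between two positive constants as $\eps\to0$. The condition on the left is equivalent to $s_i\asymp i^{-1/p}$.

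\section{A linear control problem}\label{sec-control}

An impulse in the noise produces the response $K$. A control $R$ reduces this response to $K-K*R$, where $(K*R)(t):=\int_0^tK(t-s)R(s)ds$. We weigh the remaining response against the size of the control and set
\[
J_\tau(\eps):=\inf_R\int_0^\tau\Big(\eps^{-2}\|K(t)-(K*R)(t)\|_2^2+\|R(t)\|_2^2\Big)dt .
\]
The infimum is taken over all square-integrable functions with values in the Hilbert--Schmidt operators on $U$. Clearly, $J_\tau$ is nondecreasing in $\tau$. Identities of the following type are classical in factorization and filtering theory, see \cite{GK,Du}.

\begin{lemma}\label{lem-det}
We have $\Lambda_\tau(\eps)=\int_0^\tau J_t(\eps)dt$.
\end{lemma}

\begin{proof}
The minimization can be carried out separately for each column $Re_j$. The least squares formula gives
\[
J_t(\eps)=\sum_j\big\langle(\eps^2+\cL_t\cL_t^*)^{-1}Ke_j,Ke_j\big\rangle_{L^2(0,t;H)} .
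\]
In $L^2(0,\tau;H)$ define $k_{u,j}(t):=\one_{\{t>u\}}K(t-u)e_j$ and
\[
C(s):=\int_s^\tau\sum_jk_{u,j}\otimes k_{u,j}\,du .
\]
The integrand is continuous in trace norm, because translations are continuous in $L^2$. The operator $C(s)$ vanishes on functions supported in $(0,s)$, and on $L^2(s,\tau;H)$ it is a translate of $\cL_{\tau-s}\cL_{\tau-s}^*$. Hence
\[
-\frac{d}{ds}\log\det\big({\rm Id}+\eps^{-2}C(s)\big)=\sum_j\big\langle(\eps^2+C(s))^{-1}k_{s,j},k_{s,j}\big\rangle=J_{\tau-s}(\eps).
\]
Integration over $s\in[0,\tau]$ completes the proof.
\end{proof}

\begin{lemma}\label{lem-compare}
There is a constant $C$, depending only on $M$ and $T$, such that for all $\eps>0$ and $\tau\in(0,T]$
\[
J_T(\eps)\le C\Lambda(\eps)\qquad\text{and}\qquad\tau^2\Lambda(\eps)\le C\Lambda_\tau(\eps).
\]
\end{lemma}

\begin{proof}
Let $R$ be a control on $(0,\tau)$ and $G:=K-K*R$. Choose $t_0\in(0,\tau)$ with $\|G(t_0)\|_2^2\le\tau^{-1}\int_0^\tau\|G\|_2^2dt$. By the semigroup property, the control $R\one_{(0,t_0)}$ leaves the response $G(t)$ for $t\le t_0$ and $S_{t-t_0}G(t_0)$ for $t>t_0$. Thus $J_T\le(1+M^2T/\tau)J_\tau$. Lemma \ref{lem-det} now yields $\Lambda_\tau\ge\frac\tau2J_{\tau/2}\ge c\tau^2J_T$ with $c=c(M,T)>0$, as well as $\Lambda\le TJ_T$. Both assertions follow.
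\end{proof}

In particular, $\beta_*$ does not depend on the time horizon.

\section{Existence of solutions}\label{sec-existence}

In this section we suppose Assumptions \ref{ass-ell} and \ref{ass-hol}. Let $\Omega^0$ be the space of triples $(W,\mu,r)$, where $W=(W^j)$ is a sequence of continuous paths, $\mu$ is a counting measure and $r\in\X$. We use uniform convergence for each $W^j$, and for $\mu$ any Polish topology generating the usual $\sigma$-algebra. Then $\Omega^0$ is Polish. Let $\cF_t^0$ be generated by the restrictions of $W$, $\mu$ and $r$ to $[0,t]$.

Let $\cM$ be the set of laws on $\Omega^0$ under which $W$ and $\mu$ are a Wiener process and a Poisson random measure with respect to $(\cF_t^0)$. Equivalently, $(W,\mu)$ has the prescribed law, and its increments after $t$ are independent of $\cF_t^0$ for every $t$. Let $\cS$ be the set of those $P\in\cM$ under which $r=\cI(r)$. This is the set of laws of solutions. The stochastic integrals do not change under an absolutely continuous change of measure within $\cM$. Hence $\cM$ and $\cS$ are convex, and
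\begin{equation}\label{ac}
Q\in\cS,\quad Q'\in\cM,\quad Q'\ll Q\qquad\text{imply}\qquad Q'\in\cS .
\end{equation}

\begin{lemma}\label{lem-compact}
Let $P_n\in\cM$, and suppose that $\|r-\cI(r)\|_\X\to0$ in $P_n$-probability. Then $(P_n)$ is tight, and all its limit points belong to $\cS$. In particular, $\cS$ is compact.
\end{lemma}

\begin{proof}
Choose kernels $K_m(t)=\sum_{j\le m}k_{m,j}(t)\langle e_j,\cdot\rangle$ with $\tn{K-K_m}\to0$, where the $k_{m,j}$ are $C^1$-functions with finite dimensional range and $k_{m,j}(0)=0$. Put
\[
\cI_m:=h+K_m\star\Sigma(\cdot,r)=h+\sum_{j\le m}\int_0^\cdot k_{m,j}'(\cdot-s)N_s^jds,
\]
where $N_t^j:=\int_0^t\langle\Sigma(s,r)^*e_j,d\mathbb W_s\rangle$. By \eqref{iso}, $\cI_m\to\cI(r)$ in mean square, uniformly over $\cM$. For fixed $m$, the process $\cI_m-h$ takes values in a finite dimensional space, and its $H^1$-norm is bounded in mean square, uniformly over $\cM$. Thus the laws of $\cI(r)$ are tight, and so is $(P_n)$.

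Suppose that $P_n\to P$ along a subsequence. The law of $(W,\mu)$ is fixed, so expectations converge for all bounded functions which are measurable in $(W,\mu)$ and continuous in $r$, see \cite{JM}. Therefore the independence of increments passes to the limit, and $P\in\cM$.

By \eqref{hol}, the map $x\mapsto\Sigma(\cdot,x)^*e_j$ is bounded and continuous from $\X$ to $L^2(0,T;\mathbb U)$. Let $\mathcal A_l$ be the operator on the latter space which replaces a function, on each cell of the grid of mesh $T/l$, by its average over the preceding cell (by $0$ on the first cell), and then projects onto the first $l$ basis vectors of $\mathbb U$. These contractions converge strongly to the identity, hence uniformly on compact sets. Apply $\mathcal A_l$ to the integrands of the $N^j$, and call the resulting process $\cI_{m,l}$. By tightness and the It\^o isometry, $\cI_{m,l}\to\cI_m$ in mean square, uniformly over $P$ and the $P_n$. Moreover, $\cI_{m,l}$ is measurable in $(W,\mu)$ and continuous in $r$. It follows that
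\[
\E_P\big[\|r-\cI(r)\|_\X\wedge1\big]=\lim_n\E_{P_n}\big[\|r-\cI(r)\|_\X\wedge1\big]=0.\qedhere
\]
\end{proof}

For $\delta>0$ let $(\theta_\delta x)_t:=x_{t-\delta}\one_{\{t>\delta\}}$. The \emph{delayed scheme}
\begin{equation}\label{scheme}
Y=h+K\star\Sigma(\cdot,\theta_\delta Y)
\end{equation}
is solved explicitly, one interval of length $\delta$ after the other. The law $P^\delta\in\cM$ of $(W,\mu,Y)$ is therefore uniquely determined. By \eqref{iso},
\begin{equation}\label{eta}
\E\|Y-\theta_\delta Y\|_\X^2\le\eta(\delta)^2:=2\|h-\theta_\delta h\|_\X^2+8L^2T\tn{K-\theta_\delta K}^2,
\end{equation}
and $\eta(\delta)\to0$ as $\delta\to0$.

\begin{theorem}\label{thm-exist}
Suppose that Assumptions \ref{ass-ell} and \ref{ass-hol} are fulfilled. Then \eqref{spde} has a solution. If $\alpha=0$, every null sequence of delays has a subsequence along which $P^\delta$ converges to an element of $\cS$.
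\end{theorem}

\begin{proof}
By \eqref{hol}, \eqref{iso} and \eqref{eta} we have $\E\|Y-\cI(Y)\|_\X^2\le\tn{K}^2L^2\eta(\delta)^{2\beta}$. Now apply Lemma \ref{lem-compact}.
\end{proof}

\section{Uniqueness in law and stability}\label{sec-unique}

We now impose the condition
\begin{equation}\label{cond}
\liminf_{\eps\to0}\eps^{2\beta}\Lambda(\eps)<\infty .
\end{equation}
It holds whenever $\beta>\beta_*$. In the situation of \eqref{power} it also holds for $\beta=\beta_*$. We denote relative entropy by ${\rm Ent}(\cdot\,|\,\cdot)$.

\begin{proposition}\label{prop-entropy}
Suppose that Assumptions \ref{ass-ell}, \ref{ass-hol} and condition \eqref{cond} are fulfilled, and that $\alpha=0$. Let $P$ be the limit of $P^\delta$ along a null sequence $\mathcal D$ of delays. Then ${\rm Ent}(P\,|\,Q)<\infty$ for every $Q\in\cS$.
\end{proposition}

\begin{proof}
In this proof, the constants $C$ do not depend on $\eps$.

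\emph{Step 1: Choice of the control.} By Lemma \ref{lem-compare} there are $c>0$ and a null sequence of values $\eps$ with $J_T(\eps)<c\eps^{-2\beta}$. Fix such an $\eps$. The cost is continuous in $R$. Hence we find a control $R(t)=\sum_{j\le m}\varrho_j(t)\langle e_j,\cdot\rangle$, with $C^1$-functions $\varrho_j$ vanishing near $0$, such that $G:=K-K*R$ satisfies
\begin{equation}\label{control}
\tn{G}^2\le c\eps^{2-2\beta},\qquad\tn{R}^2\le c\eps^{-2\beta}.
\end{equation}
Then choose $\delta\in\mathcal D$ such that $\delta\le\eps$, $\eta(\delta)\le\eps$ and $R=0$ on $[0,\delta]$.

\emph{Step 2: The coupling.} On $(\Omega^0,Q)$ we solve the system
\begin{align*}
\tilde W&=W+\int_0^\cdot u_sds,&u_t&=\sigma(t,r)^{-1}v_t,\\
v&=R\,\tilde\star\,\Delta,&\Delta_t&=\Sigma(t,r)-\Sigma(t,\theta_\delta Y),\\
Y&=h+K\,\tilde\star\,\Sigma(\cdot,\theta_\delta Y),
\end{align*}
where $\tilde\star$ denotes convolution with respect to $(\tilde W,\mu-\nu)$. Suppose that all processes are known up to time $l\delta$. Then $v$ and $\theta_\delta Y$ are known up to time $(l+1)\delta$, and they determine $u$, $\tilde W$, $\Delta$ and $Y$ up to that time. So the system is solved by induction. The process $v$ is continuous, as integration by parts shows.

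On $[l\delta,(l+1)\delta]$ the norm of $u$ is bounded by a finite random variable which is known at time $l\delta$. Novikov's criterion, applied conditionally on each of these intervals, shows that
\[
d\tilde Q:=\exp\Big(-\int_0^T\langle u_t,dW_t\rangle-\frac12\int_0^T\|u_t\|^2dt\Big)dQ
\]
is a probability measure. Under $\tilde Q$, the process $\tilde W$ is a Wiener process and $\mu$ keeps the compensator $\nu$. Therefore $(\tilde W,\mu,Y)$ has the law $P^\delta$. Since $\sigma(t,r)dW_t=\sigma(t,r)d\tilde W_t-v_tdt$, the stochastic Fubini theorem (see \cite{DZ} and \cite[App.~A]{FTT}) gives
\begin{equation}\label{diff}
r-Y=K\,\tilde\star\,\Delta-\cL v=G\,\tilde\star\,\Delta .
\end{equation}

\emph{Step 3: Estimates.} Write $\tilde\E$ for the expectation under $\tilde Q$, and put
\[
d^2:=\tilde\E\|r-Y\|_\X^2,\qquad e^2:=\tilde\E\int_0^T\|\Delta_t\|^2dt<\infty .
\]
From \eqref{iso}, \eqref{control} and \eqref{diff} we get $d\le C\eps^{1-\beta}e$. From \eqref{hol}, \eqref{eta} and Jensen's inequality we get $e\le L(d+\eps)^\beta$. Thus $d/\eps\le C(d/\eps+1)^\beta$. As $\beta<1$, this implies
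\begin{equation}\label{bounds}
d\le C\eps,\qquad e\le C\eps^\beta,\qquad\tilde\E\int_0^T\|v_t\|^2dt\le\tn{R}^2e^2\le C .
\end{equation}
In particular,
\begin{equation}\label{ent}
{\rm Ent}(\tilde Q\,|\,Q)=\frac12\tilde\E\int_0^T\|u_t\|^2dt\le C .
\end{equation}

\emph{Step 4: Passage to the limit.} We claim that $\tilde Q\to P$ weakly as $\eps\to0$. We know that the law $P^\delta$ of $(\tilde W,\mu,Y)$ converges to $P$, and that $d\to0$. It remains to show, for each $j$, that
\begin{equation}\label{shift}
\sup_{t\le T}|\tilde W_t^j-W_t^j|=\sup_{t\le T}\big|\big\langle v,\one_{[0,t]}(\sigma(\cdot,r)^{-1})^*e_j\big\rangle_{L^2(0,T;U)}\big|
\end{equation}
tends to zero in $\tilde Q$-probability.

The operator $\cL$ is injective. Indeed, $y=\cL w$ satisfies
\[
\langle y_t,\zeta\rangle=\int_0^t\big(\langle y_s,A^*\zeta\rangle+\langle Bw_s,\zeta\rangle\big)ds,\qquad\zeta\in\mathcal D(A^*),
\]
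so $y=0$ forces $Bw=0$ and $w=0$. Hence $\cL^*$ has dense range. For every compact set $\mathcal C\subset L^2(0,T;U)$ and every $\kappa>0$, we can thus cover $\mathcal C$ by finitely many $\kappa$-balls with centres in this range. This gives a constant $C(\mathcal C,\kappa)$ with
\begin{equation}\label{ehrling}
\sup_{\zeta\in\mathcal C}|\langle v,\zeta\rangle|\le\kappa\|v\|+C(\mathcal C,\kappa)\|\cL v\|_\X .
\end{equation}
The laws of $r$ under the measures $\tilde Q$ are tight, because $d\to0$. The map $(t,x)\mapsto\one_{[0,t]}(\sigma(\cdot,x)^{-1})^*e_j$ is continuous by Assumptions \ref{ass-ell} and \ref{ass-hol}. So, with probability arbitrarily close to one, all test functions in \eqref{shift} lie in a compact set independent of $\eps$. By \eqref{diff} and \eqref{bounds}, $v$ is bounded in mean square and $\tilde\E\|\cL v\|_\X^2\le2\tn{K}^2e^2+2d^2\to0$. Now \eqref{ehrling} proves the claim.

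Relative entropy is weakly lower semicontinuous, so \eqref{ent} yields ${\rm Ent}(P\,|\,Q)\le C$.
\end{proof}

\begin{theorem}\label{thm-unique}
Suppose that Assumptions \ref{ass-ell} and \ref{ass-hol} are fulfilled with $\beta>\beta_*$ or, more generally, with an exponent satisfying \eqref{cond}. Then \eqref{spde} has a solution for each $h\in\X$, and the law of $(W,\mu,r)$ is the same for all solutions.
\end{theorem}

\begin{proof}
Let $P\in\cS$ be a limit of the delayed scheme, as provided by Theorem \ref{thm-exist}. Let $Q$ be an extreme point of $\cS$. Proposition \ref{prop-entropy} shows that $P\ll Q$, and Theorem \ref{thm-extreme} then gives $Q=P$. Thus the compact convex set $\cS$ has only one extreme point. By the Krein--Milman theorem, $\cS=\{P\}$.
\end{proof}

\begin{corollary}
Suppose that the hypotheses of Theorem \ref{thm-unique} hold and that $\alpha=0$. If $r^n$ are adapted processes with $\|r^n-\cI(r^n)\|_\X\to0$ in probability, then $r^n$ converges in law to the solution. In particular, this applies to the delayed scheme \eqref{scheme}, and to solutions of equations whose coefficients converge uniformly to $\Sigma$.
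\end{corollary}

\begin{proof}
Combine Lemma \ref{lem-compact} and Theorem \ref{thm-unique}.
\end{proof}

\section{Non-uniqueness below the critical exponent}\label{sec-nonunique}

We construct a volatility which reads one bit from the path on a short interval and transmits it, amplified, to the next interval. Let $\chi:\mathbb R\to[0,1]$ be equal to $0$ on $(-\infty,1/3]$, equal to $1$ on $[2/3,\infty)$, and affine in between.

\begin{theorem}\label{thm-nonunique}
Let $0<\beta<\beta_*$. There are a non-anticipating Borel function $\sigma:[0,T]\times\X\to[1,2]$ and a constant $L$ with
\[
|\sigma(t,x)-\sigma(t,x')|\le L\|x^t-(x')^t\|_\X^\beta\qquad\text{for all }t,x,x',
\]
such that, for every $h_0\in H$, the equation
\[
dr_t=Ar_t\,dt+\sigma(t,r)B\,dW_t,\qquad r_0=h_0,
\]
has two strong solutions whose laws are mutually singular on every interval $[0,t]$, $t>0$.
\end{theorem}

\begin{proof}
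Let $t_k:=T/k$ and $I_k:=(t_{k+1},t_k]$. Split $I_k$ into its first half $I_k^-$ and its second half $I_k^+$, both of length $\tau_k\asymp k^{-2}$. Put $\eps_k:=2^{-k}$ and $\delta_k:=\eps_k^\beta$.

\emph{Step 1: Removing the past.} Define $\Pi_k:\X\to L^2(I_k^+;H)$ by
\[
(\Pi_kx)_t:=x_t-\frac1{\tau_k}\int_{I_k^-}S_{t-s}x_sds .
\]
This operator uses $x$ only on $I_k$, has norm at most $1+M$, and annihilates the orbits $t\mapsto S_{t-t_{k+1}}y$, $y\in H$. Let $Z_t^k:=\int_{t_{k+1}}^tK(t-s)dW_s$ for $t\in I_k$, and $\xi_k:=\Pi_kZ^k$. Suppose that $r_t=S_th_0+\int_0^tK(t-s)c_sdW_s$, where the bounded predictable scalar process $c$ equals an $\cF_{t_{k+1}}$-measurable variable $c^{(k)}$ on $I_k$. Then
\begin{equation}\label{filter}
\Pi_kr=c^{(k)}\xi_k .
\end{equation}

\emph{Step 2: Detecting the volatility.} The centred Gaussian variable $\xi_k$ is a sum of two independent terms, coming from the noise on $I_k^-$ and on $I_k^+$. The covariance of the second term is a translate of $\cL_{\tau_k}\cL_{\tau_k}^*$. By the min-max principle, the eigenvalues $c_{k,i}^2$ of the covariance of $\xi_k$ therefore satisfy $c_{k,i}\ge s_i(\tau_k)$. Set
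\[
N_k:=\sum_i\min\big(1,c_{k,i}^2/\eps_k^2\big).
\]
For $0\le y\le4^k\|\cL\|^2$ we have $\log(1+y)\le Ck\min(1,y)$. Fix $b\in(\beta,\beta_*)$. By Lemma \ref{lem-compare} and the definition of $\beta_*$, there is $k_0$ such that
\begin{equation}\label{Nk}
N_k\ge\frac{\Lambda_{\tau_k}(\eps_k)}{Ck}\ge\frac{\Lambda(\eps_k)}{C'k^5}\ge\eps_k^{-2b},\qquad k\ge k_0 .
\end{equation}
From now on let $k\ge k_0$. Let $\Theta_k$ be the contraction which multiplies the $i$-th eigenvector by $\min(1,\eps_k/c_{k,i})$, and which is the identity on the kernel of the covariance. Put
\[
m_k:=\eps_k\sqrt{N_k},\qquad\Upsilon_k:=\|\Theta_k\xi_k\|/m_k .
\]
The variable $\|\Theta_k\xi_k\|^2$ is a sum of squares of independent Gaussians with variances $\min(c_{k,i}^2,\eps_k^2)$. Its mean is $m_k^2$ and its variance is at most $2\eps_k^2m_k^2$. Hence $\E|\Upsilon_k-1|^2\le\E|\Upsilon_k^2-1|^2\le2/N_k$, and
\[
\PP\big(|\Upsilon_k-1|>\delta_k/6\big)\le72\,\eps_k^{2(b-\beta)} .
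\]
By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{good}
|\Upsilon_k-1|\le\delta_k/6\qquad\text{for all large }k .
\end{equation}

\emph{Step 3: The coefficient.} Define
\[
\psi_k(x):=\chi\Big(\frac1{\delta_k}\Big(\frac{\|\Theta_k\Pi_kx\|}{m_k}-1\Big)\Big),\qquad
\sigma(t,x):=1+\delta_k\psi_{k+1}(x)\quad\text{for }t\in I_k,
\]
and let $\sigma:=1$ at all remaining times. As $I_{k+1}$ precedes $I_k$, the function $\sigma$ is non-anticipating. By \eqref{Nk} we have $\delta_km_k\ge\eps_k$, so $\psi_k$ has Lipschitz constant at most $3(1+M)/\eps_k$. Since $\psi_k$ takes values in $[0,1]$,
\[
\delta_k|\psi_{k+1}(x)-\psi_{k+1}(x')|\le\eps_k^\beta\Big(\frac{3(1+M)\|x-x'\|_\X}{\eps_{k+1}}\Big)^\beta=\big(6(1+M)\|x-x'\|_\X\big)^\beta .
\]
Applied to $x^t$ and $(x')^t$, this is the asserted H\"older condition.

\emph{Step 4: Two solutions.} Consider the random maps
\[
F_k:[0,1]\to[0,1],\qquad F_k(a):=\chi\Big(\frac{(1+\delta_ka)\Upsilon_k-1}{\delta_k}\Big).
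\]
They depend only on the noise in $I_k$. Whenever the inequality in \eqref{good} holds, we have $F_k(0)=0$ and $F_k(1)=1$. Therefore, for $\iota\in\{0,1\}$, the sequence in
\[
a_k^\iota:=\lim_{n\to\infty}F_{k+1}\circ\dots\circ F_n(\iota)
\]
is almost surely eventually constant. The variable $a_k^\iota$ is determined by the noise up to time $t_{k+1}$. Moreover, $a_k^\iota=F_{k+1}(a_{k+1}^\iota)$, and $a_k^\iota=\iota$ for all large $k$.

Let $c^\iota:=1+\delta_ka_k^\iota$ on $I_k$, and $c^\iota:=1$ at all remaining times. Define
\[
r_t^\iota:=S_th_0+\int_0^tK(t-s)c_s^\iota dW_s .
\]
By \eqref{filter} we have $\psi_{k+1}(r^\iota)=F_{k+1}(a_{k+1}^\iota)=a_k^\iota$. Thus $c^\iota=\sigma(\cdot,r^\iota)$, and $r^\iota$ is a strong solution. Finally, $\psi_k(r^\iota)\to\iota$ almost surely. This event is determined by the path on any interval $[0,t]$, which proves mutual singularity.
\end{proof}

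\begin{corollary}\label{cor-iff}
Suppose that $s_i\asymp i^{-1/p}$ with $0<p<2$, and let $\beta\in(0,1)$. Uniqueness in law holds for all equations \eqref{spde} satisfying Assumptions \ref{ass-ell} and \ref{ass-hol} if and only if $\beta\ge p/2$.
\end{corollary}

\begin{proof}
Combine \eqref{power} with Theorems \ref{thm-unique} and \ref{thm-nonunique}.
\end{proof}

\begin{example}
Let $H=U=\mathbb R^d$, $A=0$ and $B={\rm Id}$. Then $s_i\asymp1/i$, so the condition is $\beta\ge1/2$. The coefficient in Theorem \ref{thm-nonunique} is also H\"older continuous for the supremum norm. Hence the exponent $1/2$ in \cite{KS} cannot be lowered if the coefficients are allowed to depend on time.
\end{example}

\section{Equations with state dependent coefficients}\label{sec-markov}

In this section $U=H$ has an orthonormal basis $(f_j,g_j)_{j\ge1}$. The operators $A$ and $B$ act on the span of $f_j$ and $g_j$ as multiplication by $-\lambda_j\le0$ and by $b_j>0$, respectively, where
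\begin{equation}\label{diag}
1+\lambda_j\asymp j^{\,\ell},\qquad b_j^2\asymp j^{-q},\qquad\ell\ge0,\quad0\le q<2,\quad a:=\ell+q>1 .
\end{equation}
The condition $a>1$ is Assumption \ref{ass-K}. The case $\ell=2$, $q=0$ is the heat equation on the circle with space-time white noise, where an additional constant mode has no effect on what follows. The case $\lambda_j=0$, $1<q<2$ is an SDE driven by a trace class Wiener process.

\begin{lemma}\label{lem-exponent}
Under \eqref{diag} we have $n(\eps)\asymp\eps^{-2\beta_*}$ with $\beta_*=(1+\ell)/(2\ell+q)<1$.
\end{lemma}

\begin{proof}
The singular values of $v\mapsto\int_0^\cdot e^{-\lambda(\cdot-s)}v_sds$ on $L^2(0,T)$ are $(\lambda^2+\omega_l^2)^{-1/2}$, $l\ge1$. Here $\omega_l$ solves $\omega\cot(\omega T)=-\lambda$ and $\omega_lT\in[(l-\frac12)\pi,l\pi)$. So the singular values of $\cL$ are comparable to $j^{-q/2}(l+j^\ell)^{-1}$, $j,l\ge1$, each taken twice. With $j_0:=\eps^{-1/(\ell+q/2)}$ we obtain
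\[
n(\eps)\asymp\sum_{j\le j_0}\eps^{-1}j^{-q/2}\asymp j_0^{1+\ell}.
\]
The assertion follows from \eqref{power}.
\end{proof}

Without memory, the bit must be stored in the present state. We therefore replace the cascade of time intervals by a cascade of frequency blocks.

\begin{theorem}\label{thm-markov}
Suppose \eqref{diag}, and let $0<\beta<1/a$. There is a map $\sigma:H\to L(H)$ with the following properties. Each $\sigma(x)$ is diagonal with entries in $[1,2]$, we have $\|\sigma(x)-\sigma(y)\|\le L\|x-y\|^\beta$ for some $L$, and the equation
\[
dr_t=Ar_t\,dt+B\sigma(r_t)\,dW_t,\qquad r_0=0,
\]
has two solutions with different laws.
\end{theorem}

\begin{proof}
\emph{Step 1: The coefficient.} Since $a\beta<1$, we can choose $\kappa>0$ with
\begin{equation}\label{kappa}
(a/2-\kappa)(1-\beta)>(a-1)/2 .
\end{equation}
Put $\eps_k:=2^{-k(a/2-\kappa)}$ and $\delta_k:=\eps_k^\beta$. Block $k\ge0$ consists of the indices $2^k\le j<2^{k+1}$. Let $x_k'$ and $x_k''$ be the projections of $x\in H$ onto the span of the $f_j$ and of the $g_j$ in this block, respectively. Define
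\[
\psi_k(x):=\chi\Big(\frac{\|x_k'\|-\|x_k''\|}{\eps_k}\Big),
\]
and for $j$ in block $k$ let
\[
\sigma(x)f_j:=\big(1+\delta_k\psi_{k+1}(x)\big)f_j,\qquad\sigma(x)g_j:=g_j .
\]
Then
\[
\|\sigma(x)-\sigma(y)\|\le\sup_k\delta_k\big(6\|x-y\|/\eps_{k+1}\big)^\beta\le L\|x-y\|^\beta .
\]

\emph{Step 2: Truncated equations.} Fix $n\in\mathbb N$ and $\iota\in\{0,1\}$, and replace $\psi_{k+1}$ by the constant $\iota$ for all $k\ge n$. This changes $\sigma$ by at most $\delta_n$. The truncated equation is solved explicitly, first in the blocks $k\ge n$ and then in the blocks $n-1,n-2,\dots$. Denote its solution by $r$, and set
\[
z_n(t):=\iota,\qquad z_k(t):=\psi_{k+1}(r_t)\quad\text{for }k<n .
\]
The process $z_k$ is measurable with respect to the $\sigma$-algebra $\mathcal G_k$ generated by the noise in the blocks above $k$. The constants below do not depend on $n$, $k$ or $t$.

Let $1\le k\le n$ and $t\in(0,T]$. Summing over block $k$, define
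\begin{gather*}
w_k(u):=\sum_jb_j^2e^{-2\lambda_ju},\qquad V_k(t):=\int_0^tw_k(u)du,\\
\bar z_k(t):=\frac1{V_k(t)}\int_0^tw_k(t-s)z_k(s)ds .
\end{gather*}
By \eqref{diag} we have $c\,t\,2^{k(1-a)}\le V_k(t)\le C$. Given $\mathcal G_k$, the vectors $(r_t)_k'$ and $(r_t)_k''$ are centred Gaussian, and each has independent coordinates with variances at most $C2^{-ka}$. Their conditional mean square norms are $\int_0^tw_k(t-s)(1+\delta_kz_k(s))^2ds$ and $V_k(t)$. Let $D_k(t)$ be the difference of the square roots of these two quantities. Jensen's inequality and $(1+y)^2\le1+3y$ on $[0,1]$ show that
\begin{equation}\label{D}
\delta_k\bar z_k(t)\sqrt{V_k(t)}\le D_k(t)\le\tfrac32\delta_k\bar z_k(t)\sqrt{V_k(t)} .
\end{equation}
Since $\eps_k=2^{k\kappa}2^{-ka/2}$, Gaussian concentration of the norm gives
\begin{equation}\label{conc}
\PP\Big(\big|\,\|(r_t)_k'\|-\|(r_t)_k''\|-D_k(t)\big|>\eps_k/6\Big)\le\pi_k:=C\exp(-c4^{k\kappa}).
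\end{equation}

\emph{Step 3: The case $\iota=0$.} Let $p_k:=\sup_{t\le T}\E[z_k(t)]$, so that $p_n=0$. We have $z_{k-1}(t)=0$ unless the event in \eqref{conc} occurs or $D_k(t)>\eps_k/6$. By \eqref{D} and Markov's inequality, the latter event has probability at most $Cp_k/\eps_k$. Hence there is $C_1\ge2$ with
\begin{equation}\label{rec}
p_{k-1}\le\pi_k+C_1^kp_k .
\end{equation}

\emph{Step 4: The case $\iota=1$.} Let $t_k:=T/k$ and $p_k:=\sup_{t_k\le t\le T}\E[1-z_k(t)]$, so that again $p_n=0$. Take $k\ge2$ and $t\ge t_{k-1}$. The weight $w_k(t-s)$ is nondecreasing in $s$. Therefore $[t_k,t]$ carries at least the fraction $1-t_k/t\ge1/k$ of its total mass on $[0,t]$. With probability at least $1-2p_k$, the weighted average of $z_k$ over $[t_k,t]$ is at least $1/2$. In that case $\bar z_k(t)\ge1/(2k)$, and \eqref{kappa} and \eqref{D} give
\[
D_k(t)\ge c\,\delta_kk^{-3/2}2^{k(1-a)/2}\ge\eps_k
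\]
for all $k$ beyond some fixed index. If, in addition, the event in \eqref{conc} does not occur, then $z_{k-1}(t)=1$. So \eqref{rec} holds for these $k$ in this case too.

\emph{Step 5: Conclusion.} Iterating \eqref{rec} downwards from $p_n=0$ gives $p_k\le\sum_{l>k}C_1^{l^2}\pi_l$ for all large $k$. The series converges, so we can fix $k\ge2$ such that $p_k\le1/4$ for all $n>k$ and both values of $\iota$. The functional
\[
\Psi(x):=\frac2T\int_{T/2}^T\psi_{k+1}(x_t)dt
\]
is bounded and continuous on $\X$. We have shown that $\E[\Psi(r)]\le1/4$ for $\iota=0$ and $\E[\Psi(r)]\ge3/4$ for $\iota=1$. By \eqref{iso}, the truncated solutions satisfy $\E\|r-\cI(r)\|_\X^2\le\tn{K}^2T\delta_n^2$. Lemma \ref{lem-compact} thus provides, for each $\iota$, a limit point as $n\to\infty$ which solves the original equation. The two limits assign different expectations to $\Psi$.
\end{proof}

\begin{corollary}
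Let $A=0$, suppose \eqref{diag} with $\ell=0$ and $1<q<2$, and let $\beta\in(0,1)$. Uniqueness in law holds for $dr_t=B\sigma(r_t)dW_t$, for all initial values and all $\beta$-H\"older maps $\sigma:H\to L(H)$ with $\sigma$ and $\sigma^{-1}$ bounded, if and only if $\beta\ge1/q$.
\end{corollary}

\begin{proof}
Here $\beta_*=1/q=1/a$ by Lemma \ref{lem-exponent}. Apply Corollary \ref{cor-iff} and Theorem \ref{thm-markov}.
\end{proof}

\begin{remark}
For the heat equation with space-time white noise, Corollary \ref{cor-iff} and Lemma \ref{lem-exponent} show that the exact condition for path dependent coefficients is $\beta\ge3/4$. For state dependent coefficients we have uniqueness if $\beta\ge3/4$ and counterexamples if $\beta<1/2$. The range in between remains open.
\end{remark}

\begin{remark}
Assumption \ref{ass-hol} uses the operator norm on $L(U)$ and the $L^2$-norm on paths. In general it does not cover Nemytskii operators, nor functionals that are H\"older continuous only for the supremum norm, so Theorem \ref{thm-unique} does not contain the results of \cite{Han1,KS} for such coefficients. We also leave the borderline $\beta=\beta_*$ undecided for spectra that violate \eqref{cond}.
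\end{remark}

\appendix
\section{Extreme points of the set of solutions}\label{app}

The following result is a version of the theorem of Jacod and Yor \cite{JY}, based on the density criterion of Douglas \cite{Do}. Since our noise has infinitely many components and jumps, we include a proof. We use the notation of Section \ref{sec-existence}.

\begin{theorem}\label{thm-extreme}
Let $Q$ be an extreme point of $\cS$, and let $P\in\cS$ satisfy $P\ll Q$. Then $P=Q$.
\end{theorem}

\begin{proof}
Let $\mathcal V$ be the linear span of the processes $\xi(N_{t\wedge\cdot}-N_{s\wedge\cdot})$. Here $s<t$, the variable $\xi$ is bounded and $\cF_s^0$-measurable, and $N$ is either some $W^j$ or $(\mu-\nu)([0,\cdot]\times D)$ with $F(D)<\infty$. We work with the usual $Q$-augmentation $(\cF_t)$ of $(\cF_t^0)$. The elements of $\mathcal V$ are square-integrable martingales under both $P$ and $Q$.

Let $g\in L^\infty(Q)$ satisfy $\E_Q[g]=0$ and $\E_Q[gX_T]=0$ for all $X\in\mathcal V$. For small $c>0$, the processes $N$ are martingales under the probability measures $(1\pm cg)Q$. The quadratic covariations of the $W^j$ are the same as under $Q$. By L\'evy's theorem and \cite[Thm.~II.4.8]{JS}, these measures belong to $\cM$, and by \eqref{ac} they belong to $\cS$. As $Q$ is extreme, we conclude that
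\begin{equation}\label{gzero}
g=0 .
\end{equation}
By the Hahn--Banach theorem, the variables $c+X_T$ with $c\in\mathbb R$ and $X\in\mathcal V$ are therefore dense in $L^1(Q)$.

Let $Z$ be the c\`adl\`ag density process of $P$ with respect to $Q$. By Doob's inequality, $Z$ is almost surely the uniform limit of processes $c_n+X^n$ with $X^n\in\mathcal V$. In particular, $Z_0=1$. Each $X^n$ jumps only at the atoms $(t,y)$ of $\mu$, and the jump is $\phi_n(t,y)$ for a predictable function $\phi_n$. The same is then true for $Z$, with the predictable function $\phi:=\lim_n\phi_n$, which we set to zero where there is no finite limit. The compensator of $\mu$ is $\nu$ under both measures. Hence, for every predictable $f\ge0$,
\[
\E_Q\int f(Z_-+\phi)\,d\nu=\E_Q\int fZ\,d\mu=\E_P\int f\,d\mu=\E_P\int f\,d\nu=\E_Q\int fZ_-\,d\nu .
\]
Thus $\phi=0$ holds $Q\otimes\nu$-almost everywhere, and $Z$ is continuous.

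Let $\tau:=\inf\{t:|Z_t-1|\ge1/2\}\wedge T$. Then $Z_\tau$ is bounded, and for $X\in\mathcal V$ we have
\[
\E_Q[Z_\tau X_T]=\E_Q[Z_\tau X_\tau]=\E_P[X_\tau]=0 .
\]
So \eqref{gzero} applies to $g=Z_\tau-1$. It follows that $\tau=T$ and $Z_T=1$.
\end{proof}

\end{document}
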